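\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tmin}{\tau_{\min}}
\newcommand{\musrb}{\mu_{\mathrm{SRB}}}
\newcommand{\Bil}{\mathrm{Bil}^r_D}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
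\numberwithin{equation}{section}

\begin{document}

\title[Slow mixing of the MME]{The MME of a generic Sinai billiard flow\\ is not exponentially mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The flow of a finite horizon Sinai billiard mixes exponentially fast with respect to the Liouville measure. We prove that, for a generic table (dense $G_\delta$ in the $C^r$ topology, $3\le r\le\infty$), this fails for the measure of maximal entropy (MME): there are smooth observables whose correlations are not $O(e^{-\sqrt t\log t})$. On the same tables, no adapted equilibrium state of any H\"older potential is exponentially mixing. We also show that, for a sequence of times $t\to\infty$, at least $e^{ht-\sqrt t\log t}$ periodic orbits have length within $e^{-t^2}$ of $t$, where $h$ is the topological entropy. Hence there is no prime orbit theorem with a power saving error term. The proof uses a grazing periodic orbit, near which trajectories forget their past at a doubly exponential rate.
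\end{abstract}
\maketitle

\section{Introduction}

\subsection{Mixing and Orbit Counting for Hyperbolic Flows}
The periodic orbits of a mixing Anosov flow are governed by its measure of maximal entropy (MME). Margulis \cite{Mar} used the mixing of this measure to show that the number $\pi(t)$ of primitive periodic orbits of length at most $t$ is asymptotic to $e^{ht}/ht$, where $h$ is the topological entropy. For geodesic flows on negatively curved surfaces much more is true. Dolgopyat \cite{Do} proved that the equilibrium state of every H\"older potential is exponentially mixing, and Pollicott and Sharp \cite{PS} obtained the power saving
\begin{equation}\label{eq:PS}
\pi(t)=\mathrm{li}(e^{ht})+O(e^{(h-\ve)t}).
\end{equation}
Exponential mixing also holds for open planar billiards without eclipse \cite{St}, and for all H\"older equilibrium states of mixing $C^\infty$ Anosov flows in dimension three \cite{TZ}.

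Hyperbolicity alone is not enough: Ruelle \cite{Ru} and Pollicott \cite{Po} found slowly mixing suspension flows. Their roof functions are locally constant, and a contact structure rules out this degeneracy.

\subsection{The case of Sinai Billiards}
A finite horizon Sinai billiard flow is a uniformly hyperbolic contact flow with singularities, which come from grazing collisions. Baladi, Demers and Liverani \cite{BDL} proved that it mixes exponentially for the Liouville measure.

The MME of the collision map was constructed by Baladi and Demers \cite{BD} under a condition of sparse recurrence to singularities, and Demers and Korepanov \cite{DK} obtained polynomial rates of mixing for it. The MME of the flow was constructed in \cite{BCD} under a similar condition. Carrand \cite{Ca} showed that these conditions are generic in the $C^{3+\alpha}$ topology, proved that both measures exist on every table, and studied the equidistribution of periodic orbits. Climenhaga and Day \cite{CD} then proved uniqueness for the map on every table. See \cite{DL} for a survey.

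A stated aim of this program is to count the periodic orbits of the flow, and the rate of mixing of the MME of the flow was left open in \cite{BCD}. Baladi and Demers \cite[\S1.1]{BD} expressed doubts that this rate is exponential without further assumptions, but to our knowledge no lower bound was known for any table. In this paper we show that exponential mixing and \eqref{eq:PS} both fail for generic tables.

The mechanism is as follows. A trajectory which follows a suitable grazing periodic orbit for $k$ periods gets within $e^{-2^k}$ of it. A detour of $O(\log n)$ collisions therefore erases the past almost perfectly, and lengths become additive across it. A tiny perturbation of the table places the lengths of a large family of orbit segments with about $n$ collisions in a progression $\beta\bZ$, with $|\log\beta|$ slightly larger than $n$. Join $N$ such segments by detours. The resulting orbits have length $t\approx nN$, and they form a proportion $e^{-O(N\log n)}$ of all orbits. About a proportion $\beta$ of them have almost the same length. The total loss is roughly $e^{-N\log n-n}$, and optimizing in $N$ produces the exponent $\sqrt t$.

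Section~\ref{sect:chains} describes how to concatenate orbit segments. Section~\ref{sect:grazing} constructs grazing periodic orbits and the detours, and Section~\ref{sect:typical} carries out the perturbation. Section~\ref{sect:gibbs} gives Gibbs-type bounds for equilibrium states. The main results are deduced in Section~\ref{sect:clusters}.

\subsection{Precise statement of results}
A table is $Q=\bT^2\smallsetminus\bigcup_{i=1}^DB_i$, where the scatterers $B_i$ are disjoint closed convex sets with $C^r$ boundaries of positive curvature, and $r\in\{3,4,\dots,\infty\}$. We assume finite horizon: every line meets the interior of a scatterer. Describing each scatterer by its support function makes the set $\Bil$ of such tables an open subset of $C^r(\bS^1)^D$, hence a Baire space.

Let $\Phi^t$ be the billiard flow, $h>0$ its topological entropy, $T:M\to M$ the collision map, $\tau$ the free flight time, and $\musrb$ the smooth $T$-invariant probability. In the usual coordinates (arc length and angle $\varphi$ with the normal), set $\cS_0=\{|\varphi|=\pi/2\}$ and $\cS_{\pm n}=\bigcup_{i=0}^nT^{\mp i}\cS_0$.

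Every $\Phi^t$-invariant probability has the form $\nu=\mu\otimes\mathrm{Leb}/\int\tau\,d\mu$, with $\mu$ a $T$-invariant probability. We call $\nu$ \emph{adapted} if $\int|\log d(x,\cS_{\pm1})|\,d\mu<\infty$. Given a H\"older function $F$ on $\bT^2\times\bS^1$, an \emph{equilibrium state} is a measure $\nu$ maximizing $h_\nu(\Phi^1)+\int F\,d\nu$. The supremum is denoted by $P(F)$, so that $P(0)=h$. Finally, let
\[
\mathrm{Cor}^\nu_t(f,f')=\int f\cdot f'\circ\Phi^t\,d\nu-\int f\,d\nu\int f'\,d\nu .
\]
A \emph{smooth observable} is a $C^\infty$ function with compact support in $\mathring Q\times\bS^1$.

\begin{theorem}\label{thm:mixing}
There is a dense $G_\delta$ set $\cR\subset\Bil$ such that, for every $Q\in\cR$:

\noindent i) The flow has a unique MME $\nu_*$, which is Bernoulli and adapted, and there are smooth observables $f,f'$ with
\[
\limsup_{t\to\infty}\;e^{\sqrt t\log t}\,|\mathrm{Cor}^{\nu_*}_t(f,f')|=\infty ;
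\]
\noindent ii) For every H\"older function $F$ and every ergodic adapted equilibrium state $\nu$ of $F$, there are smooth observables $f,f'$ with $\limsup_{t\to\infty}\frac1t\log|\mathrm{Cor}^\nu_t(f,f')|=0$.
\end{theorem}

Uniqueness, the Bernoulli property and adaptedness come from \cite{BCD,Ca}, through Proposition~\ref{prop:nograzing}. The lower bounds are proved in Section~\ref{subsect:cor}. Our second result concerns the same tables.

\begin{theorem}\label{thm:clusters}
For every $Q\in\cR$ there is a sequence of times $t\to\infty$ along which
\[
\#\bigl\{\text{primitive periodic orbits with length in }[t-e^{-t^2},\,t+e^{-t^2}]\bigr\}\ \ge\ e^{ht-o(\sqrt t\log t)} .
\]
\end{theorem}

Let $\zeta(z)=\prod_\gamma(1-e^{-z\ell(\gamma)})^{-1}$, where $\gamma$ ranges over the primitive periodic orbits and $\ell(\gamma)$ is the length.

\begin{corollary}\label{cor:counting}
For every $Q\in\cR$:

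\noindent i) If $A$ is a $C^1$ function whose derivative grows at most exponentially, then
\[
\limsup_{t\to\infty}\;e^{-ht+\sqrt t\log t}\,|\pi(t)-A(t)|=\infty .
\]
In particular \eqref{eq:PS} fails for every $\ve>0$, even if finitely many terms $\mathrm{li}(e^{z_jt})$ are added;

\noindent ii) There is no $\ve>0$ such that $\zeta'/\zeta$ extends meromorphically to $\Re z>h-\ve$ with polynomial growth and finitely many poles, all of real part at most $h$.
\end{corollary}

Theorem~\ref{thm:clusters} and its corollary are proved in Section~\ref{subsect:orbits}.

\begin{remark}
We prove no upper bound, so we do not claim that the exponent $\sqrt t$ is optimal. The results say nothing about analytic tables, about tables that are typical in a measure sense, or about the rate of mixing of the map.
\end{remark}

\begin{remark}
Several ideas come from earlier work. The final pigeonhole argument is modelled on the locally constant examples of \cite{Ru,Po}. Dolgopyat and Jakobson \cite{DJ} and Schenck \cite{Sc} used local perturbations to adjust individual lengths of closed geodesics; in that setting \eqref{eq:PS} excludes clusters as large as ours. The square root expansion at grazing collisions is the reason for the sparse recurrence condition of \cite{BD}, and grazing periodic orbits were used in \cite{CDLZ} to construct non-adapted measures. Section~\ref{sect:chains} is a version of Katok's horseshoe construction \cite{Ka}, based on the convexity of length as in \cite{BFK}. Section~\ref{sect:gibbs} adapts the word replacement arguments of \cite{Me,GP}.
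\end{remark}

\section{Chains and Loops}\label{sect:chains}

In this section we construct families of words which can be concatenated freely. We lift the scatterers to the plane and work in a small open set $\cU\subset\Bil$, on which the following hold with uniform constants:
\begin{itemize}
\item the curvature lies in $[\kappa,1/\kappa]$, and distinct scatterers are at distance at least $\tmin$;
\item segments avoiding the interiors of the scatterers have length at most $\tau_{\max}$;
\item among any $N_0$ consecutive collisions, one has $\cos\varphi\ge c_*$.
\end{itemize}
The last two properties follow from finite horizon by compactness. Countably many such sets cover $\Bil$, so it suffices to construct $\cR$ inside $\cU$. We write $\Delta(Q,Q')$ for the largest Hausdorff distance between corresponding scatterers.

\subsection{Chains}
A \emph{letter} is an ordered pair of distinct scatterers at distance at most $\tau_{\max}$, modulo $\bZ^2$. There are finitely many letters. A \emph{word} is a sequence of letters describing a sequence $(B_j)$ of scatterers, the $j$th letter being $(B_j,B_{j+1})$. The number of letters of $w$ is $|w|$. The itinerary of $x\in M$ is written $(x_j)_{j\in\bZ}$.

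A \emph{chain} with a given word is a sequence of \emph{vertices} $q_j\in B_j$ such that, except at the two ends,
\begin{equation}\label{eq:chain}
e_j-e_{j-1}=2c_j\bn_j,\qquad c_j\ge0 .
\end{equation}
Here $e_j$ is the unit direction of the \emph{flight} $[q_j,q_{j+1}]$, and $\bn_j$ is the outer normal of $B_j$ at $q_j$. If $q_j$ is interior to $B_j$, we require $e_j=e_{j-1}$ and set $c_j=0$. When $c_j>0$, \eqref{eq:chain} is the law of reflection and $c_j=\cos\varphi_j$. A chain may cross scatterers. If it meets the interior of none, we call it a \emph{trajectory}.

Length is a convex function on $\prod_jB_j$, and \eqref{eq:chain} is the condition for a minimum. So chains are exactly the minimizers of length with given endpoints, and periodic chains are exactly the periodic minimizers. A limit of chains is a chain, also when the table varies. In particular every word, finite or infinite, carries a chain.

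\begin{lemma}\label{lem:local}
There are $C>0$ and $\theta<1$ such that the following holds. Let $q$ be a trajectory of $Q\in\cU$ and $q'$ a chain of $Q'\in\cU$, with the same letters for $|j|\le n$. Then
\[
|q_0-q_0'|+|e_0-e_0'|\le C\bigl(\theta^n+\Delta(Q,Q')^{1/4}\bigr).
\]
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(Q,Q')$, $d_j=q_j-q_j'$, $f_j=e_j-e_j'$ and $J_j=\langle f_j,d_j\rangle$. If $\tau_j,\tau_j'$ are the lengths of the flights, then
\begin{equation}\label{eq:flight}
\langle f_{j-1},d_j\rangle-J_{j-1}=\tfrac12(\tau_{j-1}+\tau'_{j-1})|f_{j-1}|^2\ge\tmin|f_{j-1}|^2 .
\end{equation}
The scatterer $B_j$ lies in the disc of radius $1/\kappa$ tangent to it at $q_j$. Hence $\langle\bn_j,d_j\rangle\ge\frac\kappa2|d_j|^2-C\Delta$. By convexity, $\langle\bn_j',d_j\rangle\le\Delta$. With \eqref{eq:chain} and \eqref{eq:flight}, this gives
\begin{equation}\label{eq:mono}
J_j-J_{j-1}\ge\tmin|f_{j-1}|^2+\kappa c_j|d_j|^2-C\Delta .
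\end{equation}
Note that \eqref{eq:flight} and \eqref{eq:mono} hold for any two chains.

Let $E_j=|f_{j-1}|^2+c_j|d_j|^2$ and $S_k=\sum_{|j|\le k}E_j$. If $c_j\ge c_*$, then $|J_j|\le C(E_j+E_{j+1})$. Choose such indices in $[-k-N_0-1,-k-2]$ and in $[k+1,k+N_0]$, and sum \eqref{eq:mono} between them. We get
\[
S_k\le C(S_{k+N_0+1}-S_k)+C(k+N_0)\Delta .
\]
So $S_k\le\frac{C}{C+1}S_{k+N_0+1}+(k+N_0)\Delta$. Since $S_{n-1}\le Cn$, iteration yields $S\mathrel{:=}S_{N_0+1}\le C(\theta^{4n}+\Delta)$ for some $\theta<1$. This bounds $|f_0|$.

It remains to bound $d_0$ when $c_0$ is small. Let $p_j=\langle d_j,e_j^\perp\rangle$. Then
\[
|p_{j+1}-p_j|\le C|f_j|+2c_{j+1}|d_{j+1}|\le CE_{j+1}^{1/2},
\]
and $|p_j|\le CE_j^{1/2}$ if $c_j\ge c_*$. Hence $|p_0|\le CS^{1/2}$. As $\langle\bn_0,e_0\rangle=c_0$,
\[
\tfrac\kappa2|d_0|^2-C\Delta\le\langle\bn_0,d_0\rangle\le c_0|d_0|+|p_0|\le CS^{1/2}.\qedhere
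\]
\end{proof}

The \emph{margin} $m_j$ of flight $j$ is the minimum of $c_j$, $c_{j+1}$ and the distance from the flight to the scatterers other than $B_j,B_{j+1}$. A bi-infinite chain with positive margins is a billiard orbit without tangencies, which we call \emph{regular}.

For $x\in M$, let $m(x)$ be the margin of the flight from $x$ to $Tx$. Turning the velocity of $x$ by an angle $O(m(x))$ produces a tangency, so $m(x)\ge c\,d(x,\cS_1)$. Define the \emph{radius} of a flight by $R_j=\lceil C_0(1+|\log m_j|)\rceil$, and $R(x)$ likewise. If $C_0$ is large enough, then in the setting of Lemma~\ref{lem:local},
\begin{equation}\label{eq:margin}
q,q'\text{ have the same letters on }[j-R_j,j+R_j]\quad\Longrightarrow\quad m_j'\ge\tfrac12m_j-C\Delta(Q,Q')^{1/4}.
\end{equation}

\subsection{Loops}
A \emph{gate} of size $L$ is a pair $(u,u')$ of words with $L$ letters each.

\begin{definition}
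A \emph{loop} of $Q$ at the gate $(u,u')$ is a word $w$ which begins with $u'$, ends with $u$, and is such that, in every chain with word $uwu'$, the flights of $w$ have positive margin.
\end{definition}

By compactness of the set of chains, the margins are then bounded below, and $w$ remains a loop for nearby tables. A finite concatenation of loops is a loop. A bi-infinite concatenation is the itinerary of a regular orbit, which is unique by Lemma~\ref{lem:local}.

Thus a loop $w$ defines a periodic orbit. We write $\ell(w)$ for its length and $F(w)$ for the integral of a function $F$ along it. For a set $V$ of loops, put
\[
Z_F(V)=\sum_{w\in V}e^{F(w)} .
\]

Call $x\in M$ an \emph{$L$-cut} if $R(T^jx)<L+|j|$ for all $j\in\bZ$. Its gate is $(x_{[-L,0)},x_{[0,L)})$. Suppose that $x$ and $T^nx$ are $L$-cuts, with $n\ge L$. Then the windows $[j-R_j,j+R_j]$ of the letters $0\le j<n$ lie in $[-L,n+L)$. So \eqref{eq:margin} applies to these letters in every word containing $x_{[-L,n+L)}$. In particular, if the two gates agree, then $x_{[0,n)}$ is a loop.

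\subsection{Connecting unstable curves}
Call $W$ \emph{admissible} if it is a compact $C^2$ unstable curve, or a compact arc of an unstable manifold, and is disjoint from $\cS_0$. We use three classical facts from \cite{CM}.

\begin{itemize}
\item[(B1)] \cite[Theorem 5.52, Lemma 5.27]{CM}. There is $\theta_1<1$ such that, for $W$ admissible, $W'\subset W$ an arc and $j\ge0$, the points $y\in W'$ such that $T^jy$ is within $\ve$ of an endpoint of its homogeneous component of $T^jW'$ have total length at most $C_W(\theta_1^j+|W'|)\ve$. The distortion of $T^{-j}$ on these components is uniformly bounded.
\item[(B2)] \cite[Theorem 7.31]{CM}. The images under $T^j$ of normalized length on $W$ converge weakly to $\musrb$. The measure $\musrb$ is mixing.
\item[(B3)] \cite[\S4.11]{CM}. A connected set with more than one point which avoids $\bigcup_{n\ge0}\cS_n$ contains an arc of a stable manifold.
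\end{itemize}

Let $\Sigma$ be $\cS_1$ or a vertical segment of $M$, and let $\cN_\ve(\Sigma)$ be its $\ve$-neighbourhood. An unstable curve meets $\cN_\ve(\Sigma)$ in length $O(\ve)$. Treating the components shorter and longer than $\sqrt\ve$ separately, we deduce from (B1) that
\begin{equation}\label{eq:growth}
|W'\cap T^{-j}\cN_\ve(\Sigma)|\le C_W(\theta_1^j+|W'|)\sqrt\ve .
\end{equation}

A gate of size $L$ is \emph{charged} if the $L$-cuts with this gate have positive $\musrb$-measure.

\begin{lemma}\label{lem:connect}
i) Let $W$ be admissible and $\ve>0$. For every large $L$, and then for every large $N$, all $y\in W$ outside a set of length $\ve$ have the following properties: $R(T^jy)<L+|j-N|$ for all $j\ge0$, and $(y_{[N-L,N)},y_{[N,N+L)})$ is charged.

\noindent ii) Given two charged gates of size $L$, for every large $n$ there is $x$ such that $x$ and $T^nx$ are $L$-cuts with these respective gates.
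\end{lemma}

We call $x_{[0,n)}$ as in ii) a \emph{connecting word}. The analogue of i) for stable curves and negative times holds with the same proof.

\begin{proof}
By \eqref{eq:growth}, the length of $\{y\in W: R(T^jy)\ge R\}$ is exponentially small in $R$, uniformly in $j$. So the first property in i) fails on a set whose length is exponentially small in $L$. Likewise, the $\musrb$-measure of the points which are not $L$-cuts is exponentially small in $L$. These points cover, up to a null set, the cylinders of the uncharged gates. Cylinders have boundaries of measure zero, so (B2) gives i). Part ii) is the mixing of $\musrb$.
\end{proof}

\section{Grazing Periodic Orbits}\label{sect:grazing}

In this section we show that tables with a grazing periodic orbit are meagre but dense, and we construct the detours.

Fix a smooth function $0\le\psi\le1$, supported in $(-1,1)$ and equal to $1$ near $0$. Let $y$ be a boundary point with normal angle $\vartheta_y$. A \emph{bump} of width $\rho$ and height $\lambda$ at $y$ consists in adding $\lambda\psi\bigl(2(\vartheta-\vartheta_y)/\kappa\rho\bigr)$ to the support function. Its $C^r$ size is $O(|\lambda|\rho^{-r})$ for finite $r$. If $\rho$ is small and $|\lambda|\le\rho^4$, it changes the table only within distance $\rho$ of $y$, and $\Delta\le|\lambda|$.

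\subsection{Generic absence}
The first assertion below is known in the $C^{3+\alpha}$ and $C^3$ topologies \cite{Ca,FL}. We give a proof which works for every $r$.

\begin{proposition}\label{prop:nograzing}
A generic table in $\cU$ has no periodic orbit with a tangency. The flow of such a table has a unique MME, which is Bernoulli and adapted.
\end{proposition}

\begin{proof}
Fix a periodic word, and consider the tables on which it has a periodic chain with all $c_j>0$. Summing \eqref{eq:mono} over a period shows that this is the only periodic chain. So these tables form an open set, on which the chain varies continuously. It suffices to show that the relatively closed condition ``the flight $[q_0,q_1]$ is tangent to a third scatterer $B$'' has empty interior.

Suppose that it holds on an open set. Inflate all scatterers by $\ve$. The vertex $q_j$ moves with velocity $\bn_j+\sigma_j\bn_j^\perp$, where differentiation of the critical point equation gives
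\[
\bigl(H+\mathrm{diag}(2\kappa_jc_j)\bigr)\sigma=b .
\]
Here $\kappa_j$ is the curvature at $q_j$, while the matrix $H\ge0$ and the vector $b$ depend only on the polygon $(q_j)$. Let $\bn$ be the normal of $B$ at the tangency $(1-a)q_0+aq_1$. The signed distance from $B$ to the flight has $\ve$-derivative
\[
X=(1-a)\langle\bn_0+\sigma_0\bn_0^\perp,\bn\rangle+a\langle\bn_1+\sigma_1\bn_1^\perp,\bn\rangle-1 .
\]
For small $\lambda$, we can add $\lambda$ to every $\kappa_j$ by a small perturbation which keeps the vertices and their normals fixed. So the rational function $X(\lambda)$ vanishes near $0$, hence identically. But $\sigma\to0$ as $\lambda\to\infty$, and $|\langle\bn_i,\bn\rangle|<1$ for $i=0,1$ because $c_i>0$. Thus $X(\infty)<0$, a contradiction.

For the second assertion, let $s_0$ be the infimum, over $n$ and $\varphi_0<\pi/2$, of the largest proportion of collisions with $|\varphi|>\varphi_0$ among $n$ consecutive ones. By \cite[Lemma 4.5, Theorem 1.2]{Ca}, $s_0=0$ when there is no grazing periodic orbit. By \cite[Theorem 1.4, Corollary 1.5]{BCD}, the stated conclusion holds whenever $h\min\tau>s_0\log2$.
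\end{proof}

\subsection{Density}
The density of tables with a grazing periodic orbit was conjectured by Turaev and Rom-Kedar \cite{TR}; see \cite{Os} for a partial result. We need it with a parity condition.

\begin{proposition}\label{prop:dense}
The tables with a periodic trajectory having, in each period, exactly one tangency and an odd number of other collisions are dense in $\cU$.
\end{proposition}

\begin{proof}
We perturb a given table by an arbitrarily small amount in $C^r$, where we may take $r$ finite. For $z\in\cS_0$, let $q_*$ be the position of $z$, on a scatterer $B$. The images of $\cS_0$ are unstable curves, so all but countably many $z$ have no other tangency. We regard the orbit of such a $z$ as a trajectory $(q_j)$ whose flight $0$ touches $B$ at $q_*$, the tangency not being a vertex.

\emph{Step 1: orbits which never return to $q_*$.} As $q_*$ moves at unit speed along $\partial B$, the tangent line turns at a rate equal to the curvature $\kappa_*$ at $q_*$. The corresponding Jacobi field vanishes at $q_*$ and has derivative $\kappa_*$ there. Hence the speed of $q_j$ is at least $\kappa\tmin(|j|-1)$. Moreover, this speed equals $\kappa_*$ times a positive nondecreasing function of the curvatures at the intermediate collisions. Choose $j_0$ such that the speed exceeds $1$ for $|j|>j_0$. For these $j$, the equation $q_j=q_*$ in $\bT^2$ has countably many solutions $z$.

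Now fix $z_0$ with no other tangency. Increase the curvature at its point $q_*$ slightly, keeping the point and its normal, and leaving the table unchanged near those $q_j\ne q_*$ with $|j|\le j_0$. These vertices do not move, and their speeds increase strictly. So we can arrange that none of the speeds is $1$. Then there is a small arc $I\subset\cS_0$ near $z_0$ on which $q_j\neq q_*$ for $|j|\le j_0$, and such that $TI$ and the time reversal of $T^{-1}I$ are admissible. Let $Q$ be the perturbed table.

\emph{Step 2: slow approach.} For almost every $z\in I$ and every $\delta>0$, there is $c>0$ with
\begin{equation}\label{eq:slow}
m_j\ge ce^{-\delta|j|}\quad(j\ne0),\qquad d_{\bT^2}(q_j,q_*)\ge ce^{-\delta|j|}\quad(j\in\bZ).
\end{equation}
The first bound follows from \eqref{eq:growth} and the Borel--Cantelli lemma. For the second, cut $I$ into arcs of length about $\ve_j=e^{-\delta|j|}$. On each arc, $d_{\bT^2}(q_j,q_*)<\ve_j$ forces the $j$th collision to be within $C\ve_j$ of a fixed vertical segment. By \eqref{eq:growth}, this event has total measure at most $C(\theta_1^{|j|}/\ve_j+1)\sqrt{\ve_j}$, which is summable for small $\delta$. The finitely many remaining $j$ are handled by Step 1.

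By Lemma~\ref{lem:connect} i), in both directions of time, there is $L$ such that for each large $N$ at least half of the points of $I$ satisfy
\begin{equation}\label{eq:twocuts}
R_j<L+\bigl||j|-N\bigr|\quad(j\ne0),\qquad\text{the gates at times }\pm N\text{ are charged}.
\end{equation}
So we can fix $z$ which satisfies \eqref{eq:slow}, and satisfies \eqref{eq:twocuts} for infinitely many $N$.

\emph{Step 3: closing.} For each pair of charged gates of size $L$, fix a connecting word with an odd number of letters. For $N$ as above, let $w$ consist of the letters $-N\le j<N$ of $z$, followed by the connecting word from the gate at $N$ to the gate at $-N$. Then $|w|$ is odd.

Let $\rho=e^{-2\delta N}$ and $\lambda_0=\rho^{r+5}$, with $\delta$ so small that $\theta^{N/2}=o(\lambda_0)$. For $|\lambda|\le\lambda_0$, let $Q_\lambda$ be obtained by a bump of width $\rho$ and height $\lambda$ at $q_*$. It tends to $Q$ in $C^r$ as $N\to\infty$. Let $O_\lambda$ be a periodic chain of $Q_\lambda$ with word $w$.

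By \eqref{eq:margin}, \eqref{eq:slow} and \eqref{eq:twocuts}, all flights of $O_\lambda$ other than flight $0$ have margin at least $ce^{-\delta N}-C\lambda_0^{1/4}>0$. By Lemma~\ref{lem:local}, flight $0$ stays away from all scatterers except $B$ and those at its ends. All $c_j$ are positive, so $O_\lambda$ is unique and continuous in $\lambda$.

For $|j|\le N/2$, the vertices of $O_\lambda$ are within $o(\rho)$ of the $q_j$, by Lemma~\ref{lem:local}. By \eqref{eq:slow} they avoid the bump, so they form a chain of $Q$. Applying Lemma~\ref{lem:local} again, now with $\Delta=0$, we see that flight $0$ of $O_\lambda$ is within $C\theta^{N/2}$ of flight $0$ of $z$. Its signed distance to the perturbed $B$ is therefore $-\lambda+O(\theta^{N/2})$. This vanishes for some $|\lambda|<\lambda_0$, and then $O_\lambda$ is the required trajectory.
\end{proof}

\subsection{Doubly exponential loss of memory}
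Let $Q_1\in\cU$ have a periodic trajectory $\gamma$ as in Proposition~\ref{prop:dense}. From now on the tangency counts as a vertex. We also write $\gamma$ for the word of one period, starting at the first collision after the tangency.

\begin{proposition}\label{prop:detour}
Suppose that $Q_1$ has a loop $w_0$ at the gate $(u,u')$. There are words $a,b$, a point $z\in\bT^2\times\bS^1$ and constants $C,\ve_0,\ve_1>0$ with the following properties. Let $k\ge0$ and $s=b\gamma^{2k}a$. Let $Q\in\cU$ satisfy $\Delta(Q,Q_1)\le\ve_1$ and coincide with $Q_1$ within distance $\ve_0$ of the vertices of $\gamma$. Then:

\noindent i) $s$ is a loop of $Q$;

\noindent ii) $s$ has a distinguished vertex, its \emph{centre}, at which every chain with word $s$ satisfies $d((q,e),z)\le Ce^{-2^k}$;

\noindent iii) $a$ has a distinguished vertex, the \emph{marker}, which comes after the centre. In every chain with word $usu'$, the marker is at distance at least $2\ve_0$ from the vertices of $\gamma$, and the flights of $a$ from the marker on have margin at least $\ve_1$.
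\end{proposition}

We first study the chains of $Q_1$ which follow $\gamma$ for several periods. Near the tangency, take orthonormal coordinates $(\xi,\eta)$ in which $\gamma$ travels along the $\xi$-axis and the scatterer is $\{\eta\ge\phi(\xi)\}$, where $\phi(\xi)\asymp\xi^2$. Let $y_i=(\xi_i,\eta_i)$ be the successive vertices on this scatterer, which we call \emph{passages}. Note that $\eta_i\ge0$. Let $\alpha_i^-$ and $\alpha_i^+$ be the angles of the incoming and outgoing flights with the $\xi$-axis.

\begin{lemma}\label{lem:passage}
As long as the vertices of the chain are close enough to those of $\gamma$:

\noindent i) If $\eta_{i-1}+\eta_i>0$, then the coefficient $c$ of \eqref{eq:chain} is positive at $y_i$;

\noindent ii) If $c>0$ at $y_i$, then $\eta_i+\eta_{i+1}>0$, and with $\sigma_i=\eta_{i-1}+\eta_i+\eta_{i+1}$ we have
\[
|\xi_i|+|\alpha_i^\pm|\le C\sigma_i,\qquad\eta_i\le C\sigma_i^2 .
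\]
\end{lemma}

\begin{proof}
Consider a Jacobi field $Y$ along $\gamma$ between two passages. A free flight acts by $(Y,Y')\mapsto(Y+\tau Y',Y')$, and a reflection by $(Y,Y')\mapsto-(Y,Y'+2\kappa_jY/c_j)$. The number of reflections is odd. So the total action is $-A$, where the matrix $A$ has positive entries and determinant $1$.

Since $A_{12}\ne0$, the implicit function theorem shows that the path from $y_i$ to $y_{i+1}$ is a $C^1$ function of these two points. To first order,
\[
\alpha_i^+=-\frac{A_{11}\eta_i+\eta_{i+1}}{A_{12}},\qquad\alpha_{i+1}^-=\frac{\eta_i+A_{22}\eta_{i+1}}{A_{12}} .
\]
Both angles vanish exactly when $\eta_i=\eta_{i+1}=0$. By the mean value theorem in the nonnegative variables $\eta_i,\eta_{i+1}$,
\[
-\alpha_i^+\asymp\eta_i+\eta_{i+1}\asymp\alpha_{i+1}^- .
\]
Under the hypothesis of i), $\alpha_i^->0\ge\alpha_i^+$, so the direction changes at $y_i$ and $c>0$.

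For ii), suppose that $\eta_i=\eta_{i+1}=0$. Then $y_i$ is the origin and $\alpha_i^+=0$, so the outgoing flight is tangent and $c=0$. Finally, if $c>0$, then $y_i$ lies on the boundary, and the tangent there has angle $(\alpha_i^-+\alpha_i^+)/2$. This gives $|\xi_i|\le C\sigma_i$ and $\eta_i=\phi(\xi_i)\le C\sigma_i^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:detour}]
\emph{Step 1: invariant curves of $\gamma$.} For small $\eta_0\ge0$, take a half-infinite chain which starts at $y_0=(0,\eta_0)$ and has the itinerary of $\gamma$. By Lemma~\ref{lem:local} it is asymptotic to $\gamma$. So for two such chains we have $J_j\to0$, and \eqref{eq:mono} gives
\[
\sum_{j\ge1}\bigl(|f_{j-1}|^2+c_j|d_j|^2\bigr)\le C|\eta_0-\eta_0'| .
\]
Compare first with $\gamma$ itself, and use the last step of the proof of Lemma~\ref{lem:local} at the passages. This shows that the chain is uniformly close to $\gamma$. The same inequality then shows that its first collision depends continuously on $\eta_0$.

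If $\eta_0>0$, Lemma~\ref{lem:passage} gives $c>0$ at all later passages, by induction. So the first collision has a regular future. It differs from the corresponding point of $\gamma$, and tends to it as $\eta_0\to0$. By (B3), there is a compact arc $W^s$ of a stable manifold whose points have a regular future with itinerary $\gamma\gamma\cdots$.

By time reversal, followed by an iterate of $T^{-1}$, there is an admissible curve $W^u$ whose points have a regular past with itinerary $\cdots\gamma\gamma$. Shrink it so that its positions avoid the finitely many vertices of $\gamma$. Let also $W_0^u$ and $W_0^s$ be small local unstable and stable manifolds of the periodic point of $w_0$.

\emph{Step 2: the words.} Choose $\ve_0$ small enough for Lemma~\ref{lem:passage}, and so that the positions of $W^u$ are at distance more than $3\ve_0$ from the vertices of $\gamma$. By Lemma~\ref{lem:local}, there is $k_0$ such that, for $\ve_1$ small, a chain of $Q$ which follows a run of $\gamma$'s is within $\ve_0/2$ of $\gamma$ at all vertices lying $k_0$ periods or more from both ends of the run. We call these vertices \emph{deep}. They form a chain of $Q_1$.

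Apply Lemma~\ref{lem:connect} i), with a common $L'$ and a common large $N$, to find points $x^1\in W_0^u$, $x^2\in W^s$, $x^3\in W^u$ and $x^4\in W^s_0$. We take $N$ larger than the radii of the flights in the first $k_0+3$ periods of points of $W^s$, and in the last $k_0+3$ periods of points of $W^u$. With suitable connecting words $v,v'$ and a large $k_1$, set
\[
b=w_0^{k_1}\,x^1_{[0,N)}\,v\,x^2_{[-N,0)}\,\gamma^{k_1},\qquad
a=\gamma^{k_1}\,x^3_{[0,N)}\,v'\,x^4_{[-N,0)}\,w_0^{k_1}.
\]
The marker is the vertex at which $x^3_{[0,N)}$ begins.

\emph{Step 3: margins.} Consider a chain of $Q$ with word $usu'$. The flights of the two blocks $w_0^{k_1}$ have margins bounded below, since $w_0$ is a loop and $W_0^u,W_0^s$ are small. Now consider the other flights outside the run $\gamma^{2k+2k_1}$, together with those in its first and last $k_0+3$ periods. They form a finite list which does not depend on $k_1$ or $k$. By the choice of $N$, and for $k_1$ large, the window of each lies in a region where $s$ agrees with the orbit from which that letter was taken. By \eqref{eq:margin}, their margins are bounded below if $\ve_1$ is small. Together with Lemma~\ref{lem:local} at the marker, this proves iii).

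In particular $c>0$ at the first deep passages. By Lemma~\ref{lem:passage}, this propagates to all later passages, up to those already treated at the other end. The other vertices of $\gamma$ are not grazing, and $\gamma$ touches no further scatterer. So for $\ve_0,\ve_1$ small, all deep flights have positive margin. This proves i). The argument for the deep flights used only the word $s$.

\emph{Step 4: the centre.} Let the centre $y_0$ be the passage closest to the middle of the run, and let $z$ be the position and direction of $\gamma$ at its tangency. Put $H_l=\max_{|i|\le l}\eta_i$. By Lemma~\ref{lem:passage}, $H_{l-1}\le C_1H_l^2$ for $l\le k+1$, while $H_{k+1}\le\ve_0$. We may assume that $C_1\ve_0\le e^{-1}$. Then $C_1H_1\le e^{-2^k}$, and ii) follows from Lemma~\ref{lem:passage} ii).
\end{proof}

\section{Typicality of Resonant Tables}\label{sect:typical}

In this section we define the set $\cR$. Fix a gate of size $L$, an integer $K$ and a H\"older function $F_0$. All loops are taken at this gate.

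Let $\cG_n(Q)$ be the set of words $x_{[0,n')}$, with $n\le n'\le2n$, such that $x$ and $T^{n'}x$ are $L$-cuts with the given gate and
\[
\sum_{j=0}^{n'-1}|\log m(T^jx)|\le Kn .
\]
For $n\ge L$ these words are loops. For large $n$ set
\[
\omega=\log\log n,\qquad\rho=e^{-\omega n},\qquad\beta=e^{-\omega^2n},\qquad\ve_n=e^{-n^5}.
\]

\begin{definition}\label{def:res}
The table $Q$ is \emph{$n$-resonant} if either $\cG_n(Q)$ is empty, or there are $\sigma\in\bR$, a set $V$ of loops with a common number of letters in $[n,2n]$, a loop $s$ with a distinguished vertex (its centre), and $z\in\bT^2\times\bS^1$, such that:
\begin{itemize}
\item[(R1)] $Z_{F_0-\sigma}(\cG_n(Q))\le2$ and $Z_{F_0-\sigma}(V)\ge n^{-3}$;
\item[(R2)] $|s|\le\omega\log n$, and every chain with word $s$ is within $\ve_n$ of $z$ at the centre;
\item[(R3)] $d(\ell(vs),\beta\bZ)\le\ve_n$ for every $v\in V$.
\end{itemize}
\end{definition}

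\begin{proposition}\label{prop:res}
For every $n_0$, the set of tables which are $n$-resonant for some $n\ge n_0$ contains an open and dense subset of $\cU$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:dense}, it suffices to find an open set of such tables arbitrarily near a table $Q_1$ with a trajectory $\gamma$ as above. Constants may depend on $Q_1$ and on the fixed data, but not on $n$, which is large.

\emph{Step 1: weights.} Let $\mathcal B$ be the set of $Q\in\cU$ with $\Delta(Q,Q_1)<\rho$, and let $\cG=\bigcup_{Q\in\mathcal B}\cG_n(Q)$. The margins in the definition of $\cG_n$ are at least $e^{-Kn}$, which is much larger than $\rho^{1/4}$. By \eqref{eq:margin}, every word of $\cG$ is a loop for every table of $\mathcal B$, with margins satisfying
\begin{equation}\label{eq:cost}
\prod_jm_j\ge e^{-Cn}.
\end{equation}
If $\cG$ is empty, every table of $\mathcal B$ is $n$-resonant. So we may assume that $Q_1$ has a loop. Fix one, apply Proposition~\ref{prop:detour}, and let $s=b\gamma^{2k}a$ with $k=\lceil10\log n\rceil$. Then $|s|\le\omega\log n$ and $Ce^{-2^k}\le\ve_n/2$.

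Define $\sigma$ by $Z_{F_0-\sigma}(\cG)=1$ on the table $Q_1$. The alphabet is finite, so $|\sigma|\le C$. By Lemma~\ref{lem:local}, each weight $e^{(F_0-\sigma)(w)}$ changes by a factor $1+o(1)$ as the table ranges over $\mathcal B$. Choose a set $V_0\subset\cG$ of words with a common number of letters and total weight at least $1/(n+1)$. For $v\in V_0$, let $O_v$ be the periodic orbit of $vs$ on $Q_1$, and let $y_v$ be the position of its marker.

\emph{Step 2: the points $y_v$ are separated.} Let $v\ne v'$ in $V_0$, and compare $O_v$ and $O_{v'}$ starting from the word $s$. We use the following elementary bound. If $x\in M$ has margin $m$ and $d(x,x')\le m^2/C$, then $x'$ has the same first letter as $x$, and $d(Tx,Tx')\le C\,d(x,x')/m$. Indeed, the flight of $x$ enters its target scatterer to depth at least $cm^2$ when prolonged, and $\|DT\|\le C/\cos\varphi\circ T$.

The two itineraries differ before the end of $v$. By this bound, \eqref{eq:cost} and Proposition~\ref{prop:detour} iii), the two orbits are at distance at least $e^{-Cn}$ in $M$ at the marker.

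On the other hand, $J\ge-4\ve_n^2$ at the centre, and $J_j$ is nondecreasing by \eqref{eq:mono}. If $j$ is the index of the marker, \eqref{eq:flight} gives
\[
\tmin|f_{j-1}|^2\le|f_{j-1}||d_j|+4\ve_n^2 .
\]
So $|f_{j-1}|\le C(|d_j|+\ve_n)$, and the distance in $M$ at the marker is at most $C(|d_j|+\ve_n)$. Hence, for a larger constant $C$,
\[
d_{\bT^2}(y_v,y_{v'})\ge e^{-Cn}>7\rho .
\]

\emph{Step 3: private collision points.} For $v\neq v'$, draw an arrow from $v'$ to $v$ if $O_{v'}$ has a vertex within $3\rho$ of $y_v$ in $\bT^2$. By Step 2, each vertex is this close to at most one $y_v$. Since $O_{v'}$ has at most $3n$ vertices, at most $3n$ arrows leave $v'$. Every subgraph therefore has a point of degree at most $6n$, and the graph can be properly coloured with $6n+1$ colours. Let $V$ be the heaviest colour class. Its weight is at least $2n^{-3}$, and no arrow joins two of its elements.

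\emph{Step 4: adjusting the lengths.} Fix $v\in V$, and make a bump of width $\rho$ and height $\lambda\in[0,\sqrt\beta]$ at $y_v$. Let $\ell_\lambda$ be the minimal length of a periodic polygon with word $vs$ on this table. It is continuous in $\lambda$.

The new scatterer contains the old one, as well as the point $y_v+\lambda\bn$. Moving the marker of $O_v$ to this point changes the length by $-2c\lambda+O(\lambda^2)$, where $c\ge\ve_1$. So $\ell_\lambda\le\ell_0-\ve_1\lambda$. Hence there is $\lambda_v\in[0,\beta/\ve_1]$ with $\ell_{\lambda_v}\in\beta\bZ$. Let $O_v'$ be the corresponding periodic chain. By Lemma~\ref{lem:local}, its vertices are within $C\beta^{1/4}<\rho$ of those of $O_v$.

Let $Q_2$ be obtained from $Q_1$ by making all these bumps at once. Their supports are disjoint, so the $C^r$ size of the perturbation is $O(\beta\rho^{-r})$. This tends to $0$ for every finite $r$. Also $Q_2\in\mathcal B$, and by Proposition~\ref{prop:detour} iii) the bumps avoid the $\ve_0$-neighbourhood of the vertices of $\gamma$. So that proposition applies to $Q_2$.

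By Step 3, the vertices of $O'_v$ avoid the bumps of all other elements of $V$. Thus $O'_v$ is a chain of $Q_2$. It is therefore the periodic orbit of the loop $vs$, and $\ell(vs)\in\beta\bZ$ on $Q_2$ for every $v\in V$.

Finally, let $Q$ be close enough to $Q_2$. Then $Q\in\mathcal B$, so $\cG_n(Q)\subset\cG$, and (R1) holds by Steps 1 and 3. By compactness of the set of chains, $s$ is still a loop and (R2) holds. By continuity of the finitely many lengths $\ell(vs)$, (R3) holds.
\end{proof}

Fix a countable set $\cF$ of H\"older functions which contains $0$ and is dense in $C^0(\bT^2\times\bS^1)$. By Propositions~\ref{prop:nograzing} and~\ref{prop:res}, there is a dense $G_\delta$ set $\cR$ of tables with the following two properties. They have no grazing periodic orbit. For every gate, every $K$ and every $F_0\in\cF$, they are $n$-resonant for infinitely many $n$.

\section{Gibbs-type Bounds for Equilibrium States}\label{sect:gibbs}

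In this section $Q\in\cU$ is any table, $F$ is H\"older, and $\nu$ is an ergodic adapted equilibrium state of $F$, with base measure $\mu$. Put $g=F-P(F)$ and $\bar g(x)=\int_0^{\tau(x)}g(\Phi^tx)\,dt$. By Abramov's formula,
\begin{equation}\label{eq:vp}
h_{\mu'}(T)+\int\bar g\,d\mu'\le0\quad\text{for every $T$-invariant probability }\mu',
\end{equation}
with equality for $\mu'=\mu$.

Since $\log m$ is $\mu$-integrable, $R(T^jx)=o(|j|)$ almost everywhere. So almost every point is an $L$-cut for some $L$. Fix $L$ and a gate such that the set $G$ of $L$-cuts with this gate has $\mu(G)>0$. Fix also an integer $K>2\int|\log m|\,d\mu$. From now on, constants depend only on $Q$, $F$, $\mu$ and these choices. For a set $V$ of words, let $[V]$ be the set of points whose future itinerary begins with a word of $V$.

\begin{proposition}\label{prop:gibbs}
There is $c>0$ such that:

\noindent i) $Z_g(\cG_n(Q))\ge c/n$ for all large $n$;

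\noindent ii) $\mu([V])\ge c\,Z_g(V)$ for every set $V$ of loops with a common number of letters.
\end{proposition}

Both bounds come from deleting or inserting loops in typical words. We first need the following lemma.

\begin{lemma}\label{lem:loops}
i) For loops $w_1,\dots,w_k$, we have $|g(w_1\cdots w_k)-\sum_ig(w_i)|\le Ck$.

\noindent ii) For every $N$, the set $\mathcal L_N$ of all loops with $N$ letters satisfies $Z_g(\mathcal L_N)\le C$.

\noindent iii) Let $E\subset M$ be measurable. For infinitely many $N$ there is $\cT_N\subset\mathcal L_N$ with $Z_g(\cT_N)\ge e^{-o(N)}$ and the following property. Each word of $\cT_N$ is $x_{[0,N)}$ for some $x\in G\cap T^{-N}G$ which visits $G$ and $E$ with frequencies $\mu(G)+o(1)$ and $\mu(E)+o(1)$ during $[0,N)$.
\end{lemma}

\begin{proof}
The value of $\bar g$ is a H\"older function of the two ends of the flight. By Lemma~\ref{lem:local}, the sums of $\bar g$ along two orbit segments with the same word differ by at most a constant. This proves i).

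For ii), concatenate independent words of $\mathcal L_N$ chosen with probabilities $p_w=e^{g(w)}/Z_g(\mathcal L_N)$. This defines a $T^N$-invariant measure on regular orbits, of entropy $-\sum p_w\log p_w$ for $T^N$. Apply \eqref{eq:vp} to the average of its first $N$ images. We get
\[
\log Z_g(\mathcal L_N)=\sum_wp_w\bigl(g(w)-\log p_w\bigr)\le C .
\]

For iii), ergodicity gives $\mu(G\cap T^{-N}G)\ge\mu(G)^2/2$ for infinitely many $N$. The partition by the first letter is generating, by Lemma~\ref{lem:local}. By the theorems of Birkhoff and Shannon--McMillan--Breiman, the typical points of $G\cap T^{-N}G$ give at least $e^{N(h_\mu(T)-o(1))}$ words $w$. They have the required frequencies, and $g(w)=N\int\bar g\,d\mu+o(N)$. Equality in \eqref{eq:vp} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gibbs}]
i) Let $E$ be the set of $x\in G$ which satisfy the conditions defining $\cG_n=\cG_n(Q)$ for some $n'\in[n,2n]$. By the ergodic theorem, $\mu(E)\ge\mu(G)/2$ for large $n$. Fix such an $n\ge L$, and let $N\to\infty$ as in Lemma~\ref{lem:loops} iii).

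In each word of $\cT_N$, choose $k=\lfloor\mu(G)N/10n\rfloor$ visits to $E$ at distance at least $3n$ from each other and from the ends. Delete the $k$ words of $\cG_n$ which start there. The remaining $k+1$ pieces are loops, and so is their concatenation. The original word is determined by this concatenation, the $k$ positions, and the deleted words. By Lemma~\ref{lem:loops},
\[
e^{-o(N)}\le Z_g(\cT_N)\le CN\binom Nk\bigl(C\,Z_g(\cG_n)\bigr)^k .
\]
Use $\binom Nk\le(eN/k)^k$, take $k$th roots, and let $N\to\infty$. This gives $1\le Cn\,Z_g(\cG_n)$.

ii) Let $l$ be the number of letters of the words of $V$, take $E=[V]$, and put $c_1=\mu(G)/4L$. In each word of $\cT_N$, choose $\lceil c_1N\rceil$ visits to $G$ at distance at least $L$ from each other and from the ends. Fix $0<\lambda<c_1$ and let $k=\lfloor\lambda N\rfloor$. Insert arbitrary words of $V$ at any $k$ of the chosen places. The result is a loop with $N+kl$ letters.

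Such a loop contains at most
\[
N'=\lceil(\mu([V])+o(1))N\rceil+2lk
\]
occurrences of words of $V$, since each insertion creates at most $2l$ new ones. The original word and the insertions are determined by the resulting loop and by which $k$ occurrences were inserted. So each loop is obtained at most $\binom{N'}k$ times. By Lemma~\ref{lem:loops},
\[
e^{-o(N)}\binom{\lceil c_1N\rceil}{k}\bigl(Z_g(V)/C\bigr)^k\le\binom{N'}kZ_g(\mathcal L_{N+kl})\le C\binom{N'}k .
\]
Use $(j/k)^k\le\binom jk\le(ej/k)^k$, take $k$th roots, and let $N\to\infty$. We obtain
\[
c_1Z_g(V)\le C\bigl(\mu([V])+2l\lambda\bigr),
\]
where $C$ does not depend on $V$, $l$ or $\lambda$. Let $\lambda\to0$.
\end{proof}

\section{Clusters of Lengths and Consequences}\label{sect:clusters}

In this section $Q\in\cR$, and we keep the notation of Section~\ref{sect:gibbs}. By Proposition~\ref{prop:nograzing}, we may take in particular $F=0$ and $\nu=\nu_*$. Both theorems follow from the next result.

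\begin{proposition}\label{prop:cluster}
Let $F_0\in\cF$ and $\delta=\sup|F-F_0|$. For infinitely many $n$, with $V,s,z$ as in Definition~\ref{def:res} and $N=\lfloor n/\log n\rfloor$, there are a time $t\asymp nN$ and a set $\cY$ of loops $y=v_1sv_2s\cdots v_Ns$, with $v_i\in V$, such that:

\noindent i) For $y\in\cY$, every orbit segment with word $sy$ takes a time within $e^{-t^2}$ of $t$ to go from the centre of the first $s$ to the centre of the last one;

\noindent ii) $Z_g(\cY)\ge\exp(-C\delta t-o(\sqrt t\log t))$, where $C$ does not depend on $F_0$.
\end{proposition}

\begin{proof}
Take a large $n$ for which $Q$ is $n$-resonant. By Proposition~\ref{prop:gibbs} i), $\cG_n(Q)$ is not empty, so (R1)--(R3) hold. Write $P=P(F)$. The loops of $\cG_n(Q)$ and of $V$ have length $\ell\asymp n$. If $P>\sigma$, then by (R1),
\[
c/n\le Z_g(\cG_n(Q))\le2e^{C\delta n}e^{-(P-\sigma)n\tmin}.
\]
So in all cases $n\max(P-\sigma,0)\le C(\delta n+\log n)$. Using (R1) again,
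\[
Z_g(V)\ge n^{-C}e^{-C\delta n}.
\]
We have $|g(s)|\le C\omega\log n$. By Lemma~\ref{lem:loops} i), the set of all loops $v_1s\cdots v_Ns$ has weight at least
\[
\exp(-C\delta nN-C\omega N\log n)\ge\exp(-C\delta nN-C\omega n).
\]

Consider an orbit segment with word $svs$, where $v\in V$. Its part between the two centres minimizes length for its endpoints, and so does the corresponding part of the periodic orbit of $vs$. By (R2), corresponding endpoints are within $2\ve_n$ of each other. So the length of this part is within $4\ve_n$ of $\ell(vs)$.

By (R3), each $y$ therefore determines a multiple of $\beta$ which is within $5N\ve_n$ of the time in i). This multiple is comparable to $nN$, so it takes at most $CnN/\beta$ values. Let $t$ be the value carrying the largest weight, and let $\cY$ be the corresponding set of loops. Since $t\le Cn^2$, we have $5N\ve_n\le e^{-t^2}$, which proves i). Moreover,
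\[
Z_g(\cY)\ge\exp(-C\delta t-C\omega^2n).
\]
As $\sqrt t\log t\asymp n\sqrt{\log n}$, this proves ii).
\end{proof}

\subsection{Distribution of periodic orbits}\label{subsect:orbits}

\begin{proof}[Proof of Theorem~\ref{thm:clusters}]
Take $F=F_0=0$, so that $g(w)=-h\ell(w)$ and $\delta=0$. The periodic orbit of $y\in\cY$ contains the word $sy$, so $|\ell(y)-t|\le e^{-t^2}$. Hence $\#\cY\ge e^{ht-o(\sqrt t\log t)}$.

We discard the words $y$ which are proper powers. Such a word is determined by its period and by the prefix $y_1=v_1s\cdots v_{\lceil N/2\rceil}s$. By Lemma~\ref{lem:loops} i), $\ell(y_1)\le(1-c)t$ for some $c>0$. By Lemma~\ref{lem:loops} ii), there are at most $Ce^{(1-c)ht}$ such prefixes. So the proper powers are a negligible part of $\cY$. The other words define primitive periodic orbits, and each orbit arises from at most $|y|\le Ct$ of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:counting}]
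i) Along the sequence of Theorem~\ref{thm:clusters}, $\pi$ increases by at least $e^{ht-o(\sqrt t\log t)}$ between $t-2e^{-t^2}$ and $t+e^{-t^2}$, while $A$ changes by $o(1)$. So $|\pi-A|$ is at least a third of this amount at one of the two ends.

ii) Suppose that there is such an extension, with growth $O(|z|^k)$. Decreasing $\ve$, we may assume that it is valid up to the line $\Re z=h-\ve$ and has no pole there. Let $\hat\psi(z)=\int\psi(x)e^{zx}\,dx$, with $\psi$ as in Section~\ref{sect:grazing}. For $0<\varrho<1$ and large $x_0$,
\[
\sum_\gamma\sum_{j\ge1}\ell(\gamma)\,\psi\Bigl(\frac{j\ell(\gamma)-t}{\varrho}\Bigr)=-\frac1{2\pi i}\int_{\Re z=x_0}\frac{\zeta'(z)}{\zeta(z)}\,\varrho\,\hat\psi(\varrho z)\,e^{zt}\,dz .
\]
Moving the contour to $\Re z=h-\ve$ bounds the right side by $C\varrho\,t^Ce^{ht}+C\varrho^{-k}e^{(h-\ve)t}$. With $\varrho=e^{-\ve t/(k+1)}$, this contradicts Theorem~\ref{thm:clusters}, because all terms on the left are nonnegative.
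\end{proof}

\subsection{Lower bounds on correlations}\label{subsect:cor}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
A particle which leaves a collision and flies for time $\tmin/2$ is at distance at least some $c_2>0$ from all scatterers, by the lower bound on the curvature. Let $\mathcal D$ be the Fr\'echet space of $C^\infty$ functions supported at distance at least $c_2/2$ from the scatterers.

Suppose that the conclusion of i), or of ii), fails for all $f,f'\in\mathcal D$. Put $\Theta_j(t)=\sqrt t\log t$ in the first case and $\Theta_j(t)=t/j$ in the second. The closed sets
\[
\bigl\{(f,f'):|\mathrm{Cor}^\nu_t(f,f')|\le je^{-\Theta_j(t)}\text{ for all }t\ge1\bigr\},\qquad j\ge1,
\]
cover $\mathcal D\times\mathcal D$. By Baire's theorem, one of them has nonempty interior. By bilinearity, there are then $\Theta=\Theta_j$, an integer $k$ and a constant $C'$ such that
\begin{equation}\label{eq:decay}
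|\mathrm{Cor}^\nu_t(f,f')|\le C'\|f\|_{C^k}\|f'\|_{C^k}\,e^{-\Theta(t)}\qquad(f,f'\in\mathcal D,\ t\ge1).
\end{equation}

Apply Proposition~\ref{prop:cluster}. In case i), take $F_0=F=0$. In case ii), take $F_0\in\cF$ with $C\delta<1/(j(4k+4))$. Set $\varrho=e^{-\Theta(t)/(2k+2)}$. In both cases $Z_g(s\cY)/\varrho\to\infty$, because $Z_g(s\cY)\ge e^{-C\omega\log n}Z_g(\cY)$.

Let $z_*$ be the point reached from $z$ by a straight flight of duration $\tmin/2$. Choose $f\in\mathcal D$ with $0\le f\le1$, equal to $1$ on the ball $B(z_*,\varrho/2)$, supported in $B(z_*,\varrho)$, and with $\|f\|_{C^k}\le C'\varrho^{-k}$. Each flight spends time $O(\varrho)$ in the support of $f$, so $\int f\,d\nu=O(\varrho)$. By \eqref{eq:decay},
\begin{equation}\label{eq:upper}
\int f\cdot f\circ\Phi^t\,d\nu=O\bigl(\varrho^2+\varrho^{-2k}e^{-\Theta(t)}\bigr)=O(\varrho^2).
\end{equation}

Let $E$ be the set of $x\in M$ whose itinerary contains a word $sy$, with $y\in\cY$, placed so that the centre of the first $s$ is at time $0$. By invariance and Proposition~\ref{prop:gibbs} ii), $\mu(E)\ge c\,Z_g(s\cY)$.

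A point $x\in E$ is within $\ve_n$ of $z$. It makes another collision within $\ve_n$ of $z$ at a time within $e^{-t^2}$ of $t$. Both errors are $o(\varrho)$. Hence $f(\Phi^{t'}x)=f(\Phi^{t'+t}x)=1$ whenever $|t'-\tmin/2|\le\varrho/4$, and so
\[
\int f\cdot f\circ\Phi^t\,d\nu\ \ge\ \frac{\varrho\,\mu(E)}{2\tau_{\max}}\ \ge\ c'\varrho\,Z_g(s\cY).
\]
Since $Z_g(s\cY)/\varrho\to\infty$, this contradicts \eqref{eq:upper}.
\end{proof}

\begin{remark}
The proof gives the stronger bound of Theorem~\ref{thm:mixing} i) for the ergodic adapted equilibrium states of every $F\in\cF$. Any countable family of H\"older potentials can be included in $\cF$.
\end{remark}

\end{document}
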